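# The injectivity range for the homology of general linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every infinite field $F$ we show that the kernel of $H_n(\mathrm{GL}_{n-1}(F);\mathbb Z)\to H_n(\mathrm{GL}_n(F);\mathbb Z)$ is killed by $(n-1)!$, and we prove Mirzaii's conjectural description of this kernel. We then show that rational injectivity fails in the next degree. Thus Suslin's injectivity conjecture is false. We determine exactly the fields for which it holds.

## 1. Introduction

Let $F$ be an infinite field and $G_r=\mathrm{GL}_r(F)$. Homology has integer coefficients unless others are shown. Write $\sigma\colon H_d(G_r)\to H_d(G_{r+1})$ for stabilisation.

### Known results

Suslin [Su] proved that $\sigma$ is an isomorphism for $d\le r$, and that
$$H_n(G_n)/\sigma H_n(G_{n-1})\cong K_n^M(F).$$
*Suslin's injectivity conjecture* [Sa, Problem 4.13], [BY, Remark 7.7] asserts that $\sigma$ is rationally injective for all $d$ and $r$. For $r=1$ this follows from the determinant. Borel and Yang proved it for number fields [BY, Corollary 7.6]; see also [KRS, Proposition 5.4].

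For general fields it is known when $d=r+1$. This is due to Sah [Sa] and Elbaz-Vincent [E] for $d=3$, to Mirzaii [M1] for $d=4$, and to Galatius, Kupers and Randal-Williams [GKRW, §9] in general. The last authors allow any coefficient field in which $r!$ is invertible.

Mirzaii [M2, Theorem A] defines a group $\mathcal B_n(F)$ in terms of Milnor $K$-theory, and a map
$$\kappa_n\colon \mathcal B_n(F)\big[\tfrac1{(n-2)!}\big]\longrightarrow \ker\big(H_n(G_{n-1})\to H_n(G_n)\big)\big[\tfrac1{(n-2)!}\big].$$
For $n\ge3$ he proves that $\kappa_n$ is onto under two hypotheses. The first is that $H_m(G_{m-1})\to H_m(G_m)$ is injective after inverting $(m-1)!$, for $m=n-1,n-2$. The second is that
$$H_n(G_1\times G_1\times G_{n-2})\xrightarrow{\alpha_{1*}-\alpha_{2*}}H_n(G_1\times G_{n-1})\to H_n(G_n)\to0\tag{1}$$
is exact after inverting $(n-2)!$. Here $\alpha_2$ is the inclusion, and $\alpha_1$ first swaps the two factors $G_1$. He verifies the hypotheses for $n\le4$ and conjectures them in general [M2, §1 and Conjecture 2.2].

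### New results

Block sum makes $H=\bigoplus_{r,d}H_d(G_r)$ a ring, graded-commutative with respect to $d$. Write $\wedge$ for the Pontryagin product in the homology of an abelian group. For $f\in H_*(F^\times)$, write $\langle f\rangle$ for $f$ regarded as an element of $H_*(G_1)\subset H$. Stabilisation is multiplication by the generator of $H_0(G_1)$, which we also call $\sigma$.

Let $L$ be the tensor algebra on $F^\times=H_1(F^\times)$ modulo the relations $a\otimes b+b\otimes a$. Denote its monomials by $[a_1,\dots,a_n]$. Define $\mu\colon L_n\to H_n(G_n)$ by $\mu[a_1,\dots,a_n]=\langle a_1\rangle\cdots\langle a_n\rangle$.

**Theorem 1.** *Let $n\ge2$. The following hold with integer coefficients.*

*(a) The map $L_n\oplus H_n(G_{n-1})\to H_n(G_n)$, $(w,y)\mapsto\mu(w)-\sigma y$, is onto. Its kernel is generated by the pairs*
$$\big([x,1-x,a_3,\dots,a_n],\ \langle x\wedge(1-x)\rangle\langle a_3\rangle\cdots\langle a_n\rangle\big),\qquad x\ne0,1.$$

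*(b) There is a natural homomorphism $\rho_n\colon H_n(G_n)\to H_n(G_{n-1})$ with $\rho_n\circ\sigma=(n-1)!$. In particular, $(n-1)!$ kills the kernel of $\sigma$.*

*(c) For $n\geq3$, the sequence (1) is exact.*

**Corollary 2.** *For all $n$, the map $\kappa_n$ is onto, and $H_n(G_{n-1})\to H_n(G_n)$ is split injective after inverting $(n-1)!$. If $F$ is real closed, this map is injective integrally.*

For real closed fields and $n\ge4$, injectivity was known after inverting $2$ [M2, Theorem D].

The next theorem shows that the restriction to $d\le r+1$ is necessary. The *Kronecker dimension* $\delta(F)$ is $\operatorname{trdeg}(F/\mathbb Q)+1$ in characteristic $0$, and $\operatorname{trdeg}(F/\mathbb F_p)$ in characteristic $p$.

**Theorem 3.** *Let $r\ge2$. The kernel of $H_d(G_r;\mathbb Q)\to H_d(G_{r+1};\mathbb Q)$ is infinite-dimensional in each of the following cases:*

*(a) $\delta(F)\ge r$ and $d\ge r+2$;*

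*(b) $\delta(F)\ge2$ and $d\ge2r$.*

For example, the commuting matrices
$$\mathrm{diag}(5,1),\quad \mathrm{diag}(2,\tfrac12),\quad \mathrm{diag}(3,\tfrac13),\quad \mathrm{diag}(1,t)$$
define a nonzero class in $H_4(\mathrm{GL}_2(\mathbb Q(t));\mathbb Q)$ which vanishes in $H_4(\mathrm{GL}_3(\mathbb Q(t));\mathbb Q)$.

**Corollary 4.** *(a) Suslin's injectivity conjecture holds for $F$ if and only if $\delta(F)\le1$.*

*(b) Let $F$ have infinite transcendence degree, for example $F=\mathbb R$, $\mathbb C$ or $\mathbb Q_p$, and let $r\geq1$. Then $H_d(G_r;\mathbb Q)\to H_d(G_{r+1};\mathbb Q)$ is injective if and only if $r=1$ or $d\le r+1$.*

We do not decide whether the kernel in Theorem 1(b) is always zero.

The proof of Theorem 1 builds on the $E_2$-homology computation of [GKRW] and on their idea of comparing $\coprod BG_r$ with $\mathbb N$. The proof of Theorem 3 is independent of Theorem 1. It uses the space of norms of Goldman and Iwahori [GI], through a complex analogous to Rognes's common basis complex [R].

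## 2. Two elementary facts

Scalar multiplication $F^\times\times G_r\to G_r$ makes $H$ a module over $H_*(F^\times)$. This action is also used in [M2]. Let $D_a$ be the action of $a\in H_1(F^\times)$. Scalars act diagonally on block sums and $a$ is primitive, so $D_a$ is a derivation of $H$ of degree one. We have
$$D_a\langle f\rangle=\langle a\wedge f\rangle,\qquad D_a\sigma=\langle a\rangle,\qquad D_aD_b=-D_bD_a.$$

Next, Suslin's isomorphism sends $\mu[a_1,\dots,a_n]$ to the symbol $\{a_1,\dots,a_n\}$. Hence, for $w\in L_2$, we have $\mu(w)\in\sigma H_2(G_1)$ exactly when $w$ is a combination of elements $[x,1-x]$. If $\mu(w)=\sigma y$, then $y=\det_*\mu(w)$. This proves Theorem 1(a) for $n=2$, including the relation
$$\langle x\rangle\langle1-x\rangle=\sigma\langle x\wedge(1-x)\rangle.\tag{2}$$

## 3. Proof of Theorem 1(a)

We work in the derived $\infty$-category of complexes of abelian groups with an extra grading by *rank* $n\ge0$. All tensor products are derived. Write $\mathbf M(n)$ for the rank $n$ part of $\mathbf M$, and $H_{n,d}(\mathbf M)=H_d(\mathbf M(n))$. The notation
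$$\mathbf M\ge\lambda n+c$$
means that $H_{n,d}(\mathbf M)=0$ whenever $d<\lambda n+c$. For fixed $\lambda$, the constants $c$ add under tensor products.

An *algebra* is an $E_\infty$-algebra $\mathbf A$ with $\mathbf A(0)=\mathbb Z$. Its augmentation ideal is $I\mathbf A$, and its bar construction is the algebra $\mathrm B\mathbf A=\mathbb Z\otimes_{\mathbf A}\mathbb Z$. Relative tensor products of algebras are pushouts, so $\mathrm B$ commutes with them.

**Lemma 5.** *Let $\mathbf M$ be an $\mathbf A$-module and put $\overline{\mathbf M}=\mathbb Z\otimes_{\mathbf A}\mathbf M$.*

*(i) The module $\mathbf M$ has a filtration, finite in each rank, with successive quotients $\mathbf A\otimes\overline{\mathbf M}(j)$ for $j=0,1,\dots$.*

*(ii) Suppose $\mathbf A\ge\lambda n$. Then $\mathbf M\ge\lambda n+c$ if and only if $\overline{\mathbf M}\ge\lambda n+c$. In that case $\bigoplus_n H_{n,\lambda n+c}(\overline{\mathbf M})$ is the module of indecomposables of $\bigoplus_n H_{n,\lambda n+c}(\mathbf M)$ over $\bigoplus_n H_{n,\lambda n}(\mathbf A)$.*

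*(iii) If $c\ge0$ and $I\mathrm B\mathbf A\ge2n+c+1$, then $I\mathbf A\ge2n+c$.*

*Proof.* (i) If $\mathbf M$ vanishes in ranks below $j$, then $\mathbf M(j)=\overline{\mathbf M}(j)$, and $\mathbf A\otimes\mathbf M(j)\to\mathbf M$ is an equivalence in ranks at most $j$. Pass to the cone and repeat.

(ii) The "if" direction follows from (i). The remaining claims follow from the bar filtration of $\overline{\mathbf M}$, whose quotients are $(I\mathbf A[1])^{\otimes s}\otimes\mathbf M$ for $s\ge0$.

(iii) The bar filtration of $I\mathrm B\mathbf A$ has quotients $(I\mathbf A[1])^{\otimes s}$ for $s\ge1$. In rank $n$, the terms with $s\ge2$ involve only smaller ranks of $I\mathbf A$. By induction on $n$, they lie in degrees at least $2n+2c+2$. The bound for the term $s=1$ follows. ∎

Let $\mathbf R=\bigoplus_n C_*(BG_n)$, with the algebra structure given by block sum. The rank map gives an algebra map $\mathbf R\to\mathbf N=\mathbb Z[\sigma]$. We use the following result.

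**Theorem** ([GKRW, Theorem C and §6]). *We have $\mathrm B^2\mathbf R\ge2n$. The ring $\bigoplus_nH_{n,2n}(\mathrm B^2\mathbf R)$ is the divided power algebra over $\mathbb Z$ on the double suspension of $\sigma$.*

In the notation of that paper, $H_{n,d}(\mathrm B^2\mathbf R)=H^{E_2}_{n,d-2}(\mathbf R)\cong H_{d-2n}(G_n;\mathrm{St}\otimes\mathrm{St})$ for $n\geq1$.

**Step 1. The algebra $\mathbf Q=\mathbb Z\otimes_{\mathbf R}\mathbf N$ satisfies $\mathbf Q\ge2n$.**

The algebra $\mathrm B\mathbf N$ is exterior on one class of bidegree $(1,1)$. So the homology of $\mathrm B^2\mathbf N$ is the divided power algebra on the double suspension of $\sigma$, and it lies on the line $d=2n$.

A ring endomorphism of this divided power algebra which fixes the generator is the identity, because the ring is torsion-free. Therefore $\mathrm B^2\mathbf R\to\mathrm B^2\mathbf N$ is an isomorphism on the line $d=2n$, and its cone is $\ge2n+2$.

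Applying $\mathbb Z\otimes_{\mathrm B^2\mathbf R}-$ to this cone gives $I\mathrm B^2\mathbf Q$. By Lemma 5(ii), $I\mathrm B^2\mathbf Q\ge2n+2$. Now apply Lemma 5(iii) twice.

**Step 2. Removing the positive-degree homology of $G_1$.**

Let $\mathbf V=\tau_{\ge1}\mathbf R(1)$, so that $\mathbf R(1)\simeq\mathbb Z\oplus\mathbf V$. Let $\mathbf P$ be the free algebra on $\mathbf V$, with its map to $\mathbf R$. Since $\mathbf P(n)=(\mathbf V^{\otimes n})_{h\Sigma_n}$, we have
$$\mathbf P\ge n,\qquad \bigoplus_nH_{n,n}(\mathbf P)=L.$$
The algebra $\mathrm B\mathbf P$ is free on $\mathbf V[1]$, so $\mathrm B\mathbf P\ge2n$.

The map $\mathbf V\to\mathbf N$ is null. Hence $\mathbf R\to\mathbf N$ factors through $\mathbf S=\mathbb Z\otimes_{\mathbf P}\mathbf R$. Put $\mathbf Q'=\mathbb Z\otimes_{\mathbf S}\mathbf N$. Pasting pushout squares gives
$$\mathbb Z\otimes_{\mathbf R}\mathbf S\simeq\mathrm B\mathbf P,\qquad \mathbf Q\simeq \mathrm B\mathbf P\otimes_{\mathbf S}\mathbf N,\qquad\mathbf Q'\simeq\mathbb Z\otimes_{\mathrm B\mathbf P}\mathbf Q.$$
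By Step 1 and Lemma 5(ii), $\mathbf Q'\ge2n$. Also $\mathbf Q'(1)=0$, because $\mathbf S(1)\to\mathbf N(1)$ is an equivalence.

**Step 3. The cone $\mathbf S/\sigma$ of multiplication by $\sigma$.**

We claim that $(\mathbf S/\sigma)(1)=0$, that $(\mathbf S/\sigma)(2)$ lies in degrees at least $3$, and that $(\mathbf S/\sigma)(n)$ lies in degrees at least $n+2$ for $n\ge3$.

Apply Lemma 5(i) to the $\mathbf S$-module $\mathbf N$ and take cones of $\sigma$. We have $\mathbf N/\sigma=\mathbb Z$. So for $n\ge1$, the complex $(\mathbf S/\sigma)(n)[1]$ is an iterated extension of the complexes
$$(\mathbf S/\sigma)(n-j)\otimes\mathbf Q'(j),\qquad2\le j\le n.$$
By induction, a term with $j<n$ lies in degrees at least $(n-j+1)+2j\ge n+3$. The term $j=n$ lies in degrees at least $2n$, and $2n\ge n+3$ when $n\ge3$. This proves the claim.

**Step 4. Conclusion.**

Let $\mathbf C$ be the cone of the $\mathbf P$-module map $\mathbf P\to\mathbf R/\sigma$. Then $\mathbb Z\otimes_{\mathbf P}\mathbf C$ is the positive-rank part of $\mathbf S/\sigma$. Step 3 and Lemma 5(ii) show that
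$$\mathbf C\ge n+1,\tag{3}$$
and that the $L$-module $\bigoplus_nH_{n,n+1}(\mathbf C)$ is generated in rank $2$.

We can also regard $\mathbf C$ as the cone of a map $\mathbf P\oplus\mathbf R\to\mathbf R$, where the second summand is shifted in rank by one and maps by $-\sigma$. This gives exact sequences
$$H_{n,n+1}(\mathbf C)\to L_n\oplus H_n(G_{n-1})\xrightarrow{\mu-\sigma}H_n(G_n)\to0,$$
compatible with the $L$-module structures. So the kernel of $\mu-\sigma$ is generated over $L$ by its rank $2$ part. That part was computed in §2. ∎

## 4. Proofs of Theorem 1(b), (c) and Corollary 2

**Proof of Theorem 1(b).** It suffices to construct a natural homomorphism $\Delta\colon L_n\to H_n(G_{n-1})$ with
$$\Delta[x,1-x,a_3,\dots,a_n]=(n-1)!\,\langle x\wedge(1-x)\rangle\langle a_3\rangle\cdots\langle a_n\rangle.\tag{4}$$
By part (a), the formula $\rho_n(\mu(w)-\sigma y)=\Delta(w)-(n-1)!\,y$ is then well defined.

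Let $\mathcal P$ be the free commutative ring with commuting derivations $\partial_1,\dots,\partial_n$ on one generator $s$. It is the polynomial ring over $\mathbb Z$ on $s$ and its derivatives. For $J\subset\{1,\dots,n\}$ put $\partial_J=\prod_{i\in J}\partial_i$ and $s_J=\partial_Js$. The chain rule gives
$$\Phi:=s^n\,\partial_1\cdots\partial_n\log s=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\,s^{n-|\pi|}\prod_{J\in\pi}s_J,$$
where $\pi$ runs over the set partitions of $\{1,\dots,n\}$. Thus
$$\Phi=(-1)^{n-1}(n-1)!\,s_1\cdots s_n+s\,\Theta.$$
The polynomial $\Theta$ is homogeneous of degree $n-1$ and symmetric in the indices. Each index occurs exactly once in each of its monomials.

Put $q=s\,s_{12}-s_1s_2$. Then $\partial_1\partial_2\log s=q/s^2$, so
$$\Phi=\sum_{J\sqcup J'=\{3,\dots,n\}}(\partial_Jq)\cdot s^n\partial_{J'}(s^{-2}).$$
Each factor $s^n\partial_{J'}(s^{-2})$ lies in $\mathcal P$. It is divisible by $s$ if $J\neq\emptyset$. If $J=\emptyset$, it is congruent to $(-1)^n(n-1)!\,s_3\cdots s_n$ modulo $s$. Comparing the two expressions for $\Phi$ and cancelling $s$ in the domain $\mathcal P$, we obtain
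$$\Theta\equiv(-1)^n(n-1)!\,s_{12}s_3\cdots s_n\quad\text{modulo the ideal generated by the }\partial_Jq.\tag{5}$$

Now let $a_1,\dots,a_n\in F^\times$. Adjoin odd exterior variables $\theta_1,\dots,\theta_n$ to $H$. The operators $\theta_iD_{a_i}$ are commuting derivations of the even part of the resulting ring. Map $\mathcal P$ to this even part by $s\mapsto\sigma$ and $\partial_i\mapsto\theta_iD_{a_i}$.

The image of $\Theta$ is $\theta_1\cdots\theta_n$ times an element of $H_n(G_{n-1})$. This element is multilinear in the $a_i$. It is antisymmetric because $\Theta$ is symmetric. So it defines a homomorphism on $L_n$.

If $(a_1,a_2)=(x,1-x)$, then $q$ maps to zero by (2), and hence so does each $\partial_Jq$. Therefore (5) gives (4), up to a sign that depends only on $n$. We absorb this sign into $\Delta$. ∎

**Proof of Theorem 1(c).** Let $U$ be the cokernel of $\alpha_{1*}-\alpha_{2*}$. We construct a surjective section of $U\to H_n(G_n)$.

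The map $H_n(G_1^n)\to U$ is invariant under permutations of the last $n-1$ factors, by conjugation. It is invariant under swapping the first two factors, by the definition of $U$. Cross products therefore define a map $L_n\to U$. We also have the map $H_n(G_{n-1})\to U$, $y\mapsto1\times y$, where $1$ denotes the generator of $H_0(G_1)$.

These two maps agree on each pair in part (a). To see this, put
$$u=\langle x\wedge(1-x)\rangle\langle a_4\rangle\cdots\langle a_n\rangle\in H_{n-1}(G_{n-2}).$$
Move $a_3$ to the front and use (2). The first entry of the pair then maps to $\alpha_{2*}(a_3\times1\times u)$. The second entry maps to $\alpha_{1*}(a_3\times1\times u)$. These are equal in $U$, so part (a) gives a section $H_n(G_n)\to U$.

It remains to show that the section is onto. By (3), $H_j(G_{n-1},G_{n-2})$ vanishes for $j<n-1$, and is generated by the image of $L_{n-1}$ for $j=n-1$. We have
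$$H_n(G_1\times G_{n-1})=H_n(G_{n-1})\oplus H_n(\mathbf V\otimes\mathbf R(n-1)).$$
The Künneth theorem gives an exact sequence
$$H_n(\mathbf V\otimes\mathbf R(n-2))\to H_n(\mathbf V\otimes\mathbf R(n-1))\to F^\times\otimes H_{n-1}(G_{n-1},G_{n-2}).$$
So $U$ is generated by the images of $H_n(G_{n-1})$, of $L_n$, and of $H_n(G_1\times\{1\}\times G_{n-2})$. Swapping the first two factors shows that the third image lies in the first. ∎

**Proof of Corollary 2.** The cases $n\le2$ are immediate, so let $n\ge3$. Split injectivity follows from Theorem 1(b). Parts (b) and (c) verify both hypotheses of [M2, Theorem A(ii)], so $\kappa_n$ is onto.

Let $F$ be real closed. Then $F^\times=\{\pm1\}\times W$, where $W=F^{>0}$ is a $\mathbb Q$-vector space. For $j\geq1$, the $\mathbb Q$-vector space $\bigwedge^jW$ is a summand of $L_j$, with complement killed by $2$.

Suppose $\sigma y=0$. By Theorem 1(a), there are $x_i\in F$ and $w_i\in L_{n-2}$ with
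$$y=\sum_i\langle x_i\wedge(1-x_i)\rangle\,\mu(w_i),\qquad\sum_i[x_i,1-x_i]\,w_i=0.$$
One of $x_i$ and $1-x_i$ is positive. Hence $[x_i,1-x_i]$ and $x_i\wedge(1-x_i)$ lie in the divisible summands $\bigwedge^2W$ of $L_2$ and $H_2(G_1)$. We may therefore replace each $w_i$ by its component in $\bigwedge^{n-2}W$.

Now divide every $w_i$ by $(n-1)!$. The second equation still holds, so we obtain a class $y'$ with $\sigma y'=0$ and $y=(n-1)!\,y'$. By Theorem 1(b), $y=0$. ∎

## 5. Two residue homomorphisms

Let $E$ be a field with a surjective valuation $v\colon E^\times\to\mathbb R$, valuation ring $\mathcal O$ and maximal ideal $\mathfrak m$. Fix $r\ge2$ and put
$$G=\mathrm{GL}_r(E),\qquad A=E^\times/(1+\mathfrak m),\qquad\Omega=\textstyle\bigwedge^{r-1}_{\mathbb Q}\mathbb R.$$
Let $T\subset G$ be the diagonal torus, and let $p=(p_1,\dots,p_r)\colon T\to A^r$ be the projection. Let $v_i\in H^1(T;\mathbb R)$ be the valuation of the $i$th entry. Define cup products
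$$\varepsilon_i=\prod_{j\ne i}(v_i-v_j)\in H^{r-1}(T;\Omega),\qquad\omega=(v_1-v_2)\cdots(v_1-v_r)\in H^{r-1}(T;\mathbb R).$$
In $\varepsilon_i$ the coefficients are multiplied in the exterior algebra $\bigwedge_{\mathbb Q}^*\mathbb R$, so the order of the factors is irrelevant. In $\omega$ they are multiplied in the field $\mathbb R$, so $\Sigma_r$ acts on $\omega$ by the sign character.

**Proposition 6.** *There are homomorphisms*
$$\Psi\colon H_d(G;\mathbb Q)\to H_{d-r+1}(A;\Omega),\qquad\Psi'\colon H_d(G;\mathbb Q)\to H_{d-r+1}(A^r;\mathbb R)$$
*whose values on the image of a class $\zeta\in H_d(T;\mathbb Q)$ are*
$$\Psi(\zeta)=\sum_{i=1}^r p_{i*}(\varepsilon_i\cap\zeta),\qquad\Psi'(\zeta)=\sum_{w\in\Sigma_r}\operatorname{sgn}(w)\,w_*p_*(\omega\cap\zeta).$$

For $r=2$, such maps come from the boundary map for the action on the Bruhat–Tits tree. The rest of this section proves the proposition for all $r$.

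### 5.1. An acyclic complex of norms

A basis $B=(b_1,\dots,b_r)$ of $E^r$ and a point $x\in\mathbb R^r$ define an additive norm
$$\alpha_{B,x}\Big(\sum c_ib_i\Big)=\min_i\,(v(c_i)+x_i).$$
Let $X_B\cong\mathbb R^r$ be the set of these norms for fixed $B$, and let $X=\bigcup_BX_B$. The group $G$ acts on $X$ by $(g\alpha)(u)=\alpha(g^{-1}u)$.

Let $Y_B$ be the simplicial set whose $q$-simplices are all tuples $(\alpha_0,\dots,\alpha_q)$ in $X_B$. It is contractible. Put $Y=\bigcup_BY_B$. We say that $B$ is *adapted* to the simplices of $Y_B$.

**Lemma 7.** *$Y$ has the rational homology of a point.*

*Proof.* Let $\alpha=\alpha_{B,x}$, and let $B'$ be another basis, with $b'_j=\sum_i g_{ij}b_i$. Then
$$\sum_j\alpha(b_j')\le v(\det g)+\sum_ix_i,\quad\text{with equality if and only if }\alpha\in X_{B'}.\tag{6}$$
Indeed, the statement is unchanged by rescaling basis vectors, so we may assume that $\alpha$ is zero on both bases. Then $g$ has entries in $\mathcal O$, which gives the inequality. Moreover, $\alpha\in X_{B'}$ exactly when $B$ and $B'$ span the same $\mathcal O$-module, that is, when $\det g$ is a unit.

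The left side of (6) is a continuous concave function of $x$. So $X_B\cap X_{B'}$ is closed and convex in $X_B$. Give $X$ the metric $\sup_{u\ne0}|\alpha(u)-\beta(u)|$. On each $X_B$ this is the maximum metric of $\mathbb R^r$. Hence $X_B$ is complete, and so closed in $X$.

For a finite set $\mathcal S$ of bases, put $X_{\mathcal S}=\bigcup_{B\in\mathcal S}X_B$ and $Y_{\mathcal S}=\bigcup_{B\in\mathcal S}Y_B$. These two covers have the same nerve, and their nonempty intersections are contractible. Leray's theorem for finite closed covers [Go, II.5.2], and its analogue for subcomplexes, give
$$H^*(Y_{\mathcal S};\mathbb Q)\cong H^*(\text{nerve};\mathbb Q)\cong H^*(X_{\mathcal S};\mathbb Q),\tag{7}$$
with sheaf cohomology on the right.

Let $e=(e_1,\dots,e_r)$ be the standard basis. Call a basis $(u_1,\dots,u_r)$ *unitriangular* if $u_i\in e_i+\operatorname{span}(e_1,\dots,e_{i-1})$ for all $i$. We need two facts about such bases.

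*For finitely many unitriangular bases $U$, the sets $X_U$ have a common point.* Take $\alpha=\alpha_{e,x}$ with $x_1\gg\dots\gg x_r$. Then $\alpha(u_i)=x_i$, so equality holds in (6).

*Each $X_B$ is covered by finitely many $X_U$ with $U$ unitriangular.* Let $\alpha\in X_B$ and $u=\sum c_jb_j\ne0$. Replace by $u$ a vector $b_j$ for which $v(c_j)+\alpha(b_j)$ is minimal. By (6), the new basis is still adapted to $\alpha$.

Apply this exchange $r$ times. At step $i$, the basis consists of $u_1,\dots,u_{i-1}$ and the remaining vectors of $B$. Let $u_i$ be the projection of $e_i$ to the span of those remaining vectors, along $\operatorname{span}(u_1,\dots,u_{i-1})$. Exchange $u_i$ for one of them. The final basis is unitriangular. It depends only on $B$ and the order of removal, so at most $r!$ bases arise.

Given $\mathcal S$, we can therefore choose a finite set $\mathcal U$ of unitriangular bases with $X_{\mathcal S\cup\mathcal U}=X_{\mathcal U}$. The nerve for $\mathcal U$ is a simplex. Applying (7) to $\mathcal U$ and to $\mathcal S\cup\mathcal U$ shows that $Y_{\mathcal S\cup\mathcal U}$ is rationally acyclic. Every cycle of $Y$ lies in some $Y_{\mathcal S}$, so the lemma follows. ∎

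### 5.2. Types and markings

Let $\tau=(\alpha_0,\dots,\alpha_q)$ be a simplex with adapted basis $B$. The *type* of $b\in B$ is
$$(\alpha_0(b),\dots,\alpha_q(b))\in\mathbb R^{q+1}/\mathbb R(1,\dots,1).$$
It is unchanged by rescaling $b$. Call $b$ *simple* if no other vector of $B$ has the same type.

**Lemma 8.** *The multiset of types depends only on $\tau$. Let $b\in B$ and $b'\in B'$ be simple vectors of the same type in two adapted bases. Then the coefficient of $b$ in the $B$-expansion of $b'$ is nonzero. Its class $c(B,B')\in A$ satisfies $c(B,B'')=c(B,B')\,c(B',B'')$.*

*Proof.* The assertions are unchanged by rescaling. So assume that $\alpha_0$ is zero on all basis vectors, and regard types as points of $\mathbb R^q$. Every adapted basis is then an $\mathcal O$-basis of $\Lambda=\{u:\alpha_0(u)\ge0\}$.

If $b_i$ occurs in $b'_j$ with a unit coefficient, then $\alpha_l(b_i)\ge\alpha_l(b'_j)$ for all $l$. Order $\mathbb R^q$ lexicographically. It follows, using both directions of the change of basis, that the subspace of $\Lambda/\mathfrak m\Lambda$ spanned by the basis vectors of type $\ge\gamma$ is independent of the basis. The same holds for type $>\gamma$.

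The vectors of type $\gamma$ give a basis of the quotient of these two subspaces. This proves the first claim. If the quotient is a line, then $c(B,B')$ is the ratio of the images of $b'$ and $b$ in it. This proves the other claims. ∎

Consider triples $(\tau,B,b)$ with $B$ adapted to $\tau$ and $b\in B$ simple. Identify $(\tau,B,b)$ with $(\tau,B',b')$ when $b$ and $b'$ have the same type and $c(B,B')=1$. Let $M_q$ be the $\mathbb Q$-vector space with basis the classes $[\tau,B,b]$, for $\tau\in Y_q$. Put $[\tau,B,b]=0$ when $b$ is not simple.

A vector that is not simple for $\tau$ is not simple for any face of $\tau$. Together with Lemma 8, this shows that
$$\partial[\tau,B,b]=\sum_l(-1)^l[d_l\tau,B,b]$$
is a well-defined differential on $M$.

The group $G$ acts on all three entries of a triple. The group $A$ acts by $a[\tau,B,b]=[\tau,a^{-1}B,a^{-1}b]$, and the two actions commute. By Lemma 8, the classes with a given $\tau$ and a given simple type form one free $A$-orbit. Hence each $M_q$ is a free $\mathbb Q[A]$-module, and
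$$\operatorname{tr}\colon C_*(Y;\mathbb Q)\to M_A,\qquad\tau\mapsto\sum_{b\in B}[\tau,B,b],$$
is independent of $B$. Here $M_A$ denotes the coinvariants. The map $\operatorname{tr}$ is a $G$-equivariant chain map.

### 5.3. Construction of $\Psi$

On $Y_B$ define real $1$-cocycles
$$u_{ij}(\alpha,\beta)=(\alpha-\beta)(b_i)-(\alpha-\beta)(b_j).$$
Define an $\Omega$-valued cochain on $Y_B$ by
$$\phi_{B,i}(\alpha_0,\dots,\alpha_{r-1})=\frac1{(r-1)!}\sum_{(j_1,\dots,j_{r-1})}u_{ij_1}(\alpha_0,\alpha_1)\wedge\dots\wedge u_{ij_{r-1}}(\alpha_{r-2},\alpha_{r-1}).$$
The sum runs over all orderings of $\{1,\dots,r\}\setminus\{i\}$. This cochain has three properties.

- It is a sum of cup products of cocycles, so it is a cocycle.
- Its value depends only on the type of $b_i$ and on the multiset of all types.
- It vanishes when $b_i$ is not simple, because some $u_{ij}$ then vanishes on every edge of the simplex.

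Therefore $\phi[\tau,B,b_i]=\phi_{B,i}(\tau)$ defines a $(G\times A)$-invariant chain map $\phi\colon M\to\Omega[r-1]$. Using group homology with coefficients in complexes, define $\Psi$ as the composite
$$H_d(G;\mathbb Q)\cong H_d(G;C_*(Y;\mathbb Q))\xrightarrow{\operatorname{tr}}H_d(G;M_A)\cong H_d(G\times A;M)\longrightarrow H_{d-r+1}(A;\Omega).$$
The first isomorphism is Lemma 7. The second holds because $M$ is free over $\mathbb Q[A]$. The last map is induced by $\phi$ and the projection $G\times A\to A$.

To compute $\Psi$ on $T$, use the contractible $T$-stable subcomplex $Y_e$. On it, $\operatorname{tr}$ is the sum over $i$ of the images in $M_A$ of the chain maps
$$s_i\colon C_*(Y_e;\mathbb Q)\to M,\qquad\tau\mapsto[\tau,e,e_i].$$
The map $s_i$ is equivariant along $T\to G\times A$, $g\mapsto(g,p_i(g))$. So its contribution to $\Psi$ is the cap product with the equivariant class of $\phi_{e,i}$, followed by $p_{i*}$.

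Fix $\alpha\in X_e$, and pull back along the equivariant map $ET\to Y_e$ given by $(g_0,\dots,g_q)\mapsto(g_0\alpha,\dots,g_q\alpha)$. Since $(g\alpha)(e_i)=\alpha(e_i)-v_i(g)$, we have
$$u_{ij}(g_0\alpha,g_1\alpha)=(v_i-v_j)(g_0^{-1}g_1).$$
Thus the class of $\phi_{e,i}$ is $\varepsilon_i$. This gives the formula for $\Psi$, up to an overall sign from the convention for cap products. We absorb that sign into $\Psi$.

### 5.4. Construction of $\Psi'$

Now mark all the basis vectors. Let $M'$ have as basis the classes $[\tau,B]$, where $B$ is an ordered adapted basis whose vectors are all simple. Two such classes are equal when $[\tau,B,b_i]=[\tau,B',b_i']$ for every $i$. Put $[\tau,B]=0$ if two types coincide, and define the differential as before.

The group $A^r$ acts freely by inverse rescaling of the individual vectors. Summing over the $r!$ orderings of an adapted basis gives a $G$-equivariant chain map $C_*(Y;\mathbb Q)\to M'_{A^r}$.

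In place of $\phi$, use
$$\phi'[\tau,B]=\frac1{(r-1)!}\det\big(u_{1j}(\alpha_{l-1},\alpha_l)\big)_{2\le j\le r,\ 1\le l\le r-1}\in\mathbb R.$$
On $Y_B$ this is an alternating sum of cup products of cocycles. It depends only on the ordered list of types. If two types coincide, the matrix has a zero row or two equal rows, so the determinant vanishes. Thus $\phi'$ is an invariant chain map $M'\to\mathbb R[r-1]$. The same composite as in §5.3 defines $\Psi'$.

On $Y_e$, the ordering $(e_{w(1)},\dots,e_{w(r)})$ gives a chain map to $M'$. It is equivariant along $g\mapsto(g,p_{w(1)}(g),\dots,p_{w(r)}(g))$. The pullback of $\phi'$ has class
$$\prod_{j\ge2}(v_{w(1)}-v_{w(j)})=\operatorname{sgn}(w)\,\omega.$$
Summing over $w$ gives the stated formula and completes the proof of Proposition 6. ∎

## 6. Proofs of Theorem 3 and Corollary 4

In this section all homology is rational. We use two published results.

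- **Borel–Yang [BY].** The real cohomology of $\mathrm{SL}_2(\mathbb Q)$ is the continuous cohomology of $\mathrm{SL}_2(\mathbb R)$. So it is spanned by $1$ and the hyperbolic area class in degree $2$.
- **Harder [H].** Let $\mathcal O_S$ be a ring of $S$-integers in a global function field $K$. Then $H^i(\mathrm{SL}_r(\mathcal O_S);\mathbb Q)=0$ for $i\ne0,(r-1)|S|$. Letting $S$ grow shows that $\mathrm{SL}_r(K)$ is rationally acyclic.

Conjugation by $\mathrm{diag}(-1,1)$ negates the area class, so that class contributes nothing to the Hochschild–Serre spectral sequence of the determinant. Consequently
$$\det{}_*\colon H_*(\mathrm{GL}_2(K);\mathbb Q)\xrightarrow{\ \cong\ }H_*(K^\times;\mathbb Q)\qquad\text{for }K=\mathbb Q\text{ and }K=\mathbb F_p(s).\tag{8}$$

### 6.1. Classes killed by stabilisation

Assume $\delta(F)\ge2$, and choose a subfield $K=\mathbb Q$ or $K=\mathbb F_p(s)$ of $F$. For $f,g\in H_*(K^\times;\mathbb Q)$ we have
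$$\sigma\langle g\wedge f\rangle=\langle g\rangle\langle f\rangle.\tag{9}$$
This follows from (8), since both sides have determinant $g\wedge f$.

For a class $f\in H_*(F^\times;\mathbb Q)$, let $f_{(i)}$ be its image under the inclusion of the $i$th factor of a diagonal torus. Let $m\ge3$. Choose distinct prime numbers, or distinct monic irreducible polynomials,
$$a,\ b,\ c_1,\dots,c_{m-2}\in K.$$
Put $g=c_1\wedge\dots\wedge c_{m-2}$ and
$$\eta=g_{(1)}\wedge(a_{(1)}-a_{(2)})\wedge(b_{(1)}-b_{(2)}).$$
For $t\in F^\times$, let $y_t\in H_{m+1}(G_2;\mathbb Q)$ be the image of $\eta\wedge t_{(2)}$.

**Lemma 9.** *$\sigma y_t=0$.*

*Proof.* Expanding the definition gives
$$y_t=\langle g\wedge a\wedge b\rangle\langle t\rangle-\langle g\wedge a\rangle\langle b\wedge t\rangle+\langle g\wedge b\rangle\langle a\wedge t\rangle+\langle g\rangle\langle a\wedge b\wedge t\rangle.$$
Multiply by $\sigma$ and apply (9) to the first factor of each term. We get
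$$\begin{aligned}\sigma y_t&=\langle g\rangle\big(\langle a\wedge b\rangle\langle t\rangle-\langle a\rangle\langle b\wedge t\rangle+\langle b\rangle\langle a\wedge t\rangle+\sigma\langle a\wedge b\wedge t\rangle\big)\\&=\langle g\rangle\,D_t\big(\sigma\langle a\wedge b\rangle-\langle a\rangle\langle b\rangle\big).\end{aligned}$$
The last bracket is zero by (9). ∎

### 6.2. These classes are nonzero

Suppose we are given elements of $F$ that are algebraically independent over $K$, and a real number for each. Then there is a field $E\supset F$ with a surjective real valuation $v$ that is trivial on $K$ and takes the given values.

To construct it, complete the elements to a transcendence basis of $F/K$, giving the new elements value $0$. Adjoin a variable of value $\lambda$ for each $\lambda\in\mathbb R$. Take the Gauss valuation on the resulting purely transcendental extension of $K$, and extend it to an algebraic closure $E$.

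Since $v$ is trivial on $K$, the map $K^\times\to A$ is injective. So distinct primes of $K$ are linearly independent in $A\otimes\mathbb Q$. Recall also that the rational homology of an abelian group is an exterior algebra, in which cap product with a class of degree one is contraction.

**Proof of Theorem 3(a).** Put $m=d-r+1\ge3$. Since $\delta(F)\ge r$, we can choose $t_2,\dots,t_r\in F$ algebraically independent over $K$. Choose $v$ so that $v(t_2),\dots,v(t_r)$ are linearly independent over $\mathbb Q$. Let
$$z=y_{t_2}\langle t_3\rangle\cdots\langle t_r\rangle\in H_d(G_r;\mathbb Q).$$
By Lemma 9, $\sigma z=0$.

The class $z$ is the image of the torus class $\eta\wedge\xi$, where $\xi=(t_2)_{(2)}\wedge\dots\wedge(t_r)_{(r)}$. Every $v_j$ vanishes on the factors of $\eta$, so
$$\varepsilon_i\cap(\eta\wedge\xi)=\pm\,\eta\otimes\varepsilon_i(\xi).$$
Since $g$ has positive degree, $p_{i*}\eta=0$ for $i\ne1$. We also have $p_{1*}\eta=g\wedge a\wedge b$. Finally, $v_1-v_j$ takes the value $-v(t_j)$ on $(t_j)_{(j)}$ and vanishes on the other factors of $\xi$.

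Applying Proposition 6 to the image of $z$ over $E$ gives
$$\Psi(z)=\pm\,(c_1\wedge\dots\wedge c_{m-2}\wedge a\wedge b)\otimes\big(v(t_2)\wedge\dots\wedge v(t_r)\big)\neq0.$$
Hence $z\ne0$. Pairwise disjoint choices of primes give linearly independent values of $\Psi$, so the kernel is infinite-dimensional. ∎

The example in the introduction is the case $r=2$, $(c_1,a,b)=(5,2,3)$.

**Proof of Theorem 3(b).** Put $m=d-2r+3\ge3$. Choose $t\in F$ transcendental over $K$, and choose $v$ with $v(t)=1$. Let $f_3,\dots,f_r$ be further distinct primes of $K$. The class
$$z'=y_t\,\langle f_3\wedge t\rangle\cdots\langle f_r\wedge t\rangle\in H_d(G_r;\mathbb Q)$$
satisfies $\sigma z'=0$ by Lemma 9. Since $\omega(t_{(2)}\wedge\dots\wedge t_{(r)})=\pm1$, Proposition 6 gives
$$\Psi'(z')=\pm\sum_{w\in\Sigma_r}\operatorname{sgn}(w)\,w_*\big(\eta\wedge(f_3)_{(3)}\wedge\dots\wedge(f_r)_{(r)}\big).$$
The monomials in which each $f_j$ stays in the $j$th factor come only from $w=1$ and $w=(12)$. Up to sign, their sum is
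$$(g_{(1)}-g_{(2)})\wedge(a_{(1)}-a_{(2)})\wedge(b_{(1)}-b_{(2)})\wedge(f_3)_{(3)}\wedge\dots\wedge(f_r)_{(r)}\ne0.$$
Hence $z'\neq0$. As before, disjoint choices of primes give linearly independent classes. ∎

**Proof of Corollary 4.** (a) If $\delta(F)\ge2$, the conjecture fails at $(r,d)=(2,4)$ by Theorem 3.

If $\delta(F)\le1$, then $F$ is a directed union of number fields, of global function fields, or of finite fields. Homology commutes with directed unions, so it suffices to treat these fields. Number fields are covered by [BY, Corollary 7.6]. In the other two cases $\mathrm{SL}_r$ is rationally acyclic, by Harder's theorem or by finiteness. The determinant is then a rational homology isomorphism for every $r\ge1$, and hence so is $\sigma$.

(b) Injectivity holds for $r=1$ by the determinant, for $d\le r$ by Suslin's stability theorem, and for $d=r+1$ by [GKRW] or Theorem 1(b). It fails in all other cases by Theorem 3(a). ∎
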